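\documentclass[11pt,leqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}{\noindent{\bf Proof:}}{\hfill$\Box$\medskip}
\newcommand{\slack}{\mathit{slack}}
\newcommand{\df}{\mathit{def}}
\newcommand{\opt}{\mathit{opt}}

\begin{document}

\title{Weighted Matching and $f$-factors below the $m\sqrt n$ Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Gabow and Tarjan showed in 1991 that a minimum cost perfect matching of a
general graph can be found in time $\widetilde O(m\sqrt n\log W)$, for
integral costs of magnitude at most $W$. On sparse graphs this bound has since
improved only by logarithmic factors, even though bipartite weighted matching
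and general cardinality matching now have almost-linear algorithms. We give a
deterministic algorithm that runs in time $m\,n^{2/5+o(1)}\log W$ (for
$\log W\le n^{1/10}$). It also finds a maximum weight matching in the same
time, and a maximum weight $f$-factor of a multigraph in time
$m^{7/5+o(1)}\log W$.

Previous scaling algorithms spend linear time on each dual adjustment, to find
a blocking set of augmenting paths or trails. Ours spends sublinear amortized
time. It spreads the free vertices fractionally over the search structure, and
adjusts duals where their density exceeds a moving threshold. That region is
updated by a local flow computation, which discovers blossoms as it runs.
\end{abstract}

\section{Introduction}
\label{IntroSec}

Edmonds \cite{E} gave the first polynomial algorithm for weighted matching in
general graphs. Its fastest implementation takes time $O(n(m+n\log n))$
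\cite{G18}. Scaling does better for integral weights of magnitude at most $W$.
Gabow \cite{G85} achieved time $O(mn^{3/4}\log W)$, Gabow and Tarjan \cite{GT}
time $O(m\sqrt{n\,\alpha(m,n)\log n}\,\log(nW))$, and Duan, Pettie and Su
\cite{DPS} time $O(m\sqrt n\log(nW))$. Algebraic algorithms take time
$\widetilde O(Wn^\omega)$ \cite{CGS}, which is competitive for dense graphs
with very small weights.

The situation for $f$-factors is similar. Let $\Phi=\sum_v f(v)$. A maximum
weight $f$-factor can be found in time $\widetilde O(mn^{2/3}\log W)$ in a
simple graph \cite{DHZ}, and in time $O(m\sqrt{\Phi\log\Phi}\,\log(\Phi W))$
in a multigraph \cite{G20,G21}. Like \cite{GT,DPS}, these algorithms work in
phases, each consisting of a blocking set of augmenting trails and a dual
adjustment. Gabow \cite{G21} finds a blocking set in time $O(m)$. Any
polynomial improvement must therefore use fewer phases, or phases that do not
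read the whole graph.

Two special cases have passed the square root barrier. Weighted bipartite
matching takes almost-linear time, by minimum cost flow \cite{CKL,B}. For
cardinality matching in general graphs, a recent preprint of OpenAI \cite{O}
gives a randomized algorithm with time $m^{1+o(1)}$, and Li, Li and Zhang
\cite{LLZ} give one with time $n^{2+o(1)}$. Neither treats weights. To our
knowledge \cite{DPS} has remained the best bound for weighted matching in
sparse general graphs.

We prove these deterministic time bounds (Theorem \ref{MainTheorem} and
Corollary \ref{FactorCor}):
\begin{equation}
\label{BoundsEqn}
\begin{cases}
m\,n^{2/5+o(1)}\log W&\text{minimum cost perfect matching, maximum weight matching}\\
m^{7/5+o(1)}\log W&\text{maximum weight $f$-factor of a multigraph.}
\end{cases}
\end{equation}
For sparse graphs the exponent of both problems drops from $3/2$ to $7/5$. We
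do not reach almost-linear time, and that question remains open.

To describe the approach, consider one scale at a moment when $k$ vertices are
free. Halving $k$ takes $O(k)$ augmentations and $O(n/k)$ dual adjustments.
Known methods pay linear time per augmentation or per adjustment, about
$m\min\{k,n/k\}$ in all. The worst case is $k=\sqrt n$. We halve $k$ in time
\begin{equation}
\label{HalveEqn}
m^{1+o(1)}\,(k+n/k)^{2/3}.
\end{equation}
Using this for $n^{2/5}\le k\le n^{3/5}$, and the known methods otherwise,
gives \eqref{BoundsEqn}.

The halving algorithm replaces the matching by a fractional one. The $k$ free
vertices become a \emph{load} that is spread over the outer blossoms. A dual
adjustment need not involve the whole search structure, only a closed part of
it that holds a constant fraction of the load. We find such a part by moving
load from places above a threshold $\theta$ to places below it, and taking a
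minimum cut. The work is proportional to the load moved plus the size of the
region whose load is close to $\theta$. A quadratic potential bounds the first
term. We bound the second by sweeping $\theta$ through a range of values. No
region can then stay close to $\theta$ unless its load keeps changing.

Blossoms cause two complications. First, inner blossoms can have large degree
and carry no load, so moving load does not pay for reading their edges. They
must also be expanded while they are matched fractionally. Second, the flow
network is not known in advance. Moving load into a blossom can trigger grow
and blossom steps that change the network, and we cannot afford to restart the
flow computation each time.

Two of our devices appear earlier in the cardinality algorithm of \cite{O}.
One is the fractional assignment of inner vertices to blossoms, leaving each
blossom a margin related to its size. The other is keeping a flow computation
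local by treating unexplored vertices optimistically, and locking in part of
the flow that reaches them. We use no theorem of \cite{O}. Balanced fractional
assignments were also used for online bipartite matching \cite{BHR}. What is
new here is maintaining such an assignment across dual adjustments, by means
of the sweeping threshold, and the treatment of the two complications above.
Our outer scaling loop follows \cite{GT,DPS}. We use maximum flow \cite{B} and
the minimum ratio cycle data structure of \cite{CKLMP} as black boxes.

\bigskip

Section \ref{BlossomSec} defines the fractional matchings and the steps that
modify them. Section \ref{AlgSec} states the halving algorithm. Section
\ref{ValidSec} proves it correct and Section \ref{TimeSec} proves the bound
\eqref{HalveEqn}. Section \ref{ScalingSec} gives the scaling algorithm and the
main theorem. Appendix \ref{MonitorApp} supplies the local flow routine.

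\paragraph*{Terminology and conventions}
For a function $h$ and a set $S$ we write $h(S)=\sum_{a\in S}h(a)$. The set of
edges with exactly one end in a vertex set $S$ is $\delta(S)$. Except in
Corollary \ref{FactorCor}, the input graph is simple and has no isolated
vertices. We assume $W\ge2$, and that arithmetic on $O(\log(nW))$ bits takes
constant time.

We give every vertex one \emph{stub}, an edge that has only one end. A stub at
a vertex of $S$ belongs to $\delta(S)$. Stubs have costs and are counted in
$m$. A \emph{perfect matching} is a set of edges, possibly including stubs,
that covers every vertex exactly once. Its least possible cost is $\opt$. A
\emph{port} is an end of an edge. So there are at most $2m$ ports, and every
vertex has at least one.

By \cite{B}, an integral maximum flow and a minimum cut of a network with $p$
arcs and polynomially bounded integral capacities can be found
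deterministically in time $p^{1+o(1)}$.

\section{Blossoms and spread matchings}
\label{BlossomSec}

This section reviews blossoms and duals. It then introduces the fractional
version of Edmonds' search structure.

\subsection*{Blossoms and Duals}

A \emph{blossom} is either a single vertex (a \emph{trivial} blossom) or the
union of an odd number $\ge3$ of disjoint blossoms, its \emph{children}, that
are joined into a cycle by designated \emph{cycle edges}. Let $\Omega$ be a
laminar family of blossoms that contains every vertex and the children of each
of its members. The maximal members are called \emph{nodes}. Let
$z:\Omega\to\mathbb Z$ be nonnegative on nontrivial blossoms. For integral
costs $c$ define
\[
y(v)=\sum_{S\ni v}z(S),\qquad
\slack(e)=c(e)-\sum_{S:\,e\in\delta(S)}z(S).
\]
An edge is \emph{eligible} if its slack is at most 3. We call $(\Omega,z)$ a
\emph{structure} if every slack is nonnegative and every cycle edge is
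eligible. Its \emph{gap} is $\opt-z(\Omega)$.

A \emph{matching of the structure} is a set $M$ of eligible edges, none with
two ends in the same node, such that every node meets at most one edge of $M$.
A node that meets none is \emph{free}. The structure with $M$ is
\emph{complete} if no node is free.

\begin{proposition}
\label{DualityProp}
Let $(\Omega,z)$ be a structure and $D$ a set of vertices.

(i) Any matching $M'$ of the graph that covers exactly $V-D$ has
$c(M')+y(D)\ge z(\Omega)$.

(ii) Let $M$ be a matching of the structure, and let $D$ consist of one vertex
from each free node. Adding cycle edges to $M$ gives a matching $M'$ that
covers exactly $V-D$, has at most one edge in $\delta(S)$ for each
$S\in\Omega$, and has $c(M')+y(D)\le z(\Omega)+3n$.
\end{proposition}

\begin{proof}
We have
$c(M')+y(D)=\slack(M')+\sum_S z(S)\,(|M'\cap\delta(S)|+|D\cap S|)$.
The coefficient of $z(S)$ is at least 1 since $|S|$ is odd, and it equals 1
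for trivial $S$. This gives (i). For (ii) work top down. In each blossom one
child meets $D$ or the entering matched edge. Pair up the other children along
the cycle. Every coefficient is then 1.
\end{proof}

So the gap is nonnegative, and a complete structure gives a perfect matching
of cost at most $\opt+3n$.

A \emph{dual adjustment} on two disjoint sets of nodes $O,I$ adds 1 to $z$ on
$O$ and subtracts 1 on $I$. An \emph{Edmonds search} \cite{E} decreases the
number of free nodes in time $O(m\log n)$ \cite{GMG}. We use it with eligible
edges in place of tight edges, and we allow an augmenting path to end in a
stub. An ineligible edge loses at most 2 units of slack per adjustment, so the
duals stay feasible and integral.

\subsection*{Spread Matchings}

Fix an integer $Q\ge2$. A \emph{spread matching} of a structure labels each
node \emph{outer}, \emph{inner} or \emph{neutral}. It has four components:
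\begin{itemize}
\item a matching $M$ of the structure that covers exactly the neutral nodes;
\item a forest $F$ on the other nodes, whose edges are eligible and join outer
nodes to inner nodes;
\item an integer $x(e)\ge0$ for each edge, which is 0 outside $F$;
\item an integer \emph{load} $\rho(a)\ge0$ for each port, which is 0 outside
the outer nodes.
\end{itemize}
For a node $B$ let $\rho(B)$ be the total load of all ports at vertices of
$B$, including the ports of edges inside $B$. We require two invariants.

\medskip
\noindent(I1)\quad $x(\delta(X))=Q$ for every inner node $X$, and
$x(\delta(B))+\rho(B)=Q$ for every outer node $B$.

\smallskip
\noindent(I2)\quad Every inner node has degree at least 2 in $F$.
\medskip

The \emph{deficiency} $\df$ is the number of outer nodes minus the number of
inner nodes. By (I1) the total load is $Q\cdot\df$. A spread matching yields
an ordinary matching with $\df$ free nodes: root each tree of $F$ at an outer
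node, and match each inner node to one of its children in the tree.

We use four elementary operations.

\medskip\noindent
\emph{Prune.} Delete the edges with $x=0$ from $F$. Suppose an inner node is
left with a single edge. That edge has value $Q$, so its outer end has no load
and no other edge of $F$. Make both nodes neutral and move the edge from $F$
to $M$.

\medskip\noindent
\emph{Insert} an eligible outer--inner edge whose value has become positive.
Add it to $F$. If it closes a cycle, alternately increase and decrease $x$
around the cycle until some value is 0, and delete the zero edges of the
cycle.

\medskip\noindent
\emph{Detach} an inner node $X$. For each edge $e$ of $F$ at $X$, add $x(e)$
to the load of the outer port of $e$, set $x(e)=0$, and delete $e$ from $F$.

\medskip\noindent
\emph{Pull} an outer node $B$ whose tree satisfies (I1) and (I2). Discard the
load of $B$. Then repeat the following while $x(\delta(B))>0$. Choose a port
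$a$ of positive load in the tree of $B$, and take the tree path from its node
to $B$. Decrease $\rho(a)$ by $\lambda$. Increase $x$ by $\lambda$ on the path
edges traversed from outer to inner, and decrease it by $\lambda$ on the
others. Here $\lambda\ge0$ is as large as nonnegativity allows. Delete from
$F$ the decreased edges that have value 0.

\medskip
The port $a$ always exists. Indeed the inner end of a deleted edge is on the
side away from $B$. So the tree of $B$ keeps property (I2), and therefore has
more outer nodes than inner nodes. Summing (I1) over its nodes other than $B$
shows that its load is at least $x(\delta(B))$. Each iteration empties a port
or deletes an edge. A pull discards exactly $Q$ units of load.

\subsection*{Grow, Blossom and Augment Steps}

Let $a$ be a port of an edge $e$, at an outer node $B$. Call $a$ \emph{open}
if $e$ is eligible, $e\in\delta(B)$, and $e$ does not lead to an inner node.
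For an open port we define $\mathit{step}(a)$ by four cases.

\begin{enumerate}
\item $e$ leads to a neutral node $X$ that is matched to a node $B'$ by an
edge $e'$. Make $X$ inner and $B'$ outer. Remove $e'$ from $M$, and add $e,e'$
to $F$ with $x(e)=0$ and $x(e')=Q$. This is a \emph{grow step}.

\item $e$ is a stub, or it leads to a neutral node matched by a stub. Pull
$B$ and add $e$ to $M$. In the second case remove the old stub from $M$.

\item $e$ leads to an outer node $B'$ in another tree. Pull $B$ and $B'$, and
add $e$ to $M$.

\item $e$ leads to an outer node $B'$ in the same tree. Walk along the tree
path from $B$ to $B'$.
\begin{enumerate}
\item Suppose every inner node of the path has degree 2 in $F$. Add to
$\Omega$ the blossom formed by the path and $e$, as an outer node with $z=0$.
Remove the path edges from $F$. This is a \emph{blossom step}.
\item Otherwise stop at the first inner node $X$ of larger degree. Take an
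edge $e''$ of $F$ that joins $X$ to a node $B''$ off the path. Detach $X$.
Pull $B$, $B'$ and $B''$, and add $e,e''$ to $M$.
\end{enumerate}
\end{enumerate}
Cases 2, 3 and 4(b) are \emph{augment steps}. An augment step ends by making
the newly matched nodes neutral and pruning.

\subsection*{Expand Steps}

An \emph{expand step} removes from $\Omega$ a nontrivial node $X$ that has
$z(X)=0$ and is not outer. If $X$ is neutral its children become neutral, and
$M$ is extended along the cycle.

Suppose $X$ is inner. We only expand it when every edge of $F$ has positive
value. Call a child \emph{attached} if it meets an edge of $F$. The attached
children cut the cycle into segments. (One attached child gives one segment,
the whole cycle.) An odd number of segments have odd length.

\medskip\noindent{\bf Case} \emph{One segment is odd}:
Its interior children become neutral, matched in consecutive pairs. The other
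children form a path $C_0,\ldots,C_{2j}$, $j\ge0$. The attached children have
even indices, and they include $C_0$ and $C_{2j}$. Make the even children
inner and the odd children outer. Let $q_i$ be the total value of the edges of
$F$ at $C_0,\ldots,C_{2i}$. Add the path to $F$ with
\begin{equation}
\label{ExpandEqn}
x(C_{2i}C_{2i+1})=Q-q_i,\qquad x(C_{2i+1}C_{2i+2})=q_i\qquad(0\le i<j).
\end{equation}

\noindent{\bf Case} \emph{At least three segments are odd}:
Going around the cycle, take three successive odd segments. Their first
children divide the cycle into three paths of odd length. Choose an edge of
$F$ at each of these three children. Detach $X$, pull the outer ends of the
three edges, and add the edges to $M$. Match the remaining children in
consecutive pairs. This too counts as an augment step, and it ends in the same
way.

\begin{lemma}
\label{StepLemma}
Every step preserves the structure and the spread matching. An augment step
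decreases $\df$ by 1 or 2, discards at most $3Q$ units of load, and adds at
most $Q$ units. The other steps change neither $\df$ nor any load.
\end{lemma}

\begin{proof}
No slack changes, and every edge that enters $M$, $F$ or a cycle is eligible.
A grow step clearly preserves (I1) and (I2).

The path of a blossom step has $j+1$ outer nodes and $j$ inner nodes, for some
$j$. It contains every edge of $F$ at those inner nodes. So the new node $B$
has $x(\delta(B))+\rho(B)=(j+1)Q-jQ=Q$.

The nodes pulled in an augment step lie in different trees, once the inner
node (if any) has been detached. So the pulls do not interfere. They preserve
(I1) at all the remaining nodes, and pruning restores (I2).

In \eqref{ExpandEqn} we have $0<q_i<Q$ for $i<j$, and $q_j=Q$. So the new
values are positive and satisfy (I1). Replacing $X$ by a path keeps $F$ a
forest with property (I2).
\end{proof}

\section{The halving algorithm}
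\label{AlgSec}

The algorithm \emph{halve} receives a structure of gap at most $15n$, and a
matching with $k\ge1$ free nodes. It returns a structure and a matching with
at most $k/2$ free nodes. Its parameters are
\[
R=\big\lceil(k+n/k)^{1/3}\big\rceil\ge2,\qquad
Q=\lceil16mR/k\rceil,\qquad b=\lceil m/R\rceil .
\]

The algorithm works in \emph{rounds}. Each round has a threshold $\theta$,
which cycles through $R,\ldots,2R-1$. One such cycle is a \emph{sweep}. The
\emph{class} of a port $a$ at an outer node is
\[
\text{\emph{high} if }\rho(a)\ge\theta+2,\qquad
\text{\emph{low} if }\rho(a)\le\theta-2,\qquad
\text{\emph{level} otherwise.}
\]
A high or low port is a \emph{contact} of its own node. Suppose its edge $e$
leads to an inner node $X$. The port is also a contact of $X$ if it is high
and $e$ is eligible, or if it is low and $x(e)>0$.

If a node has both a high contact and a low contact, we can \emph{transfer}
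one unit of load from the first to the second. When the node is inner, the
transfer also adds 1 to $x$ on the edge of the high contact and subtracts 1 on
the edge of the low contact. This preserves (I1).

\subsection*{The Networks}

Load is moved over longer distances by a flow. The network $N$ has a source
$s$, a sink $t$, and a vertex for each outer or inner node. An eligible edge
$e$ from an outer node $B$ to an inner node $X$ gives an arc $BX$ of infinite
capacity and an arc $XB$ of capacity $x(e)$. These are the \emph{arcs of} the
port of $e$ at $B$. Each high port $a$ gives its node a \emph{supply} of
$\rho(a)-\theta$. Each low port gives its node a \emph{demand} of 2. Supplies
and demands are the capacities of arcs from $s$ and to $t$, called
\emph{terminal arcs}.

To \emph{apply} an integral flow, add to $x(e)$ the net flow from $B$ to $X$.
Remove the supply that was used from the high ports, and add the demand that
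was met to the low ports, keeping within each port's contribution. This
preserves (I1). We count it as one transfer for each unit of flow.

We can afford to read only a small part of $N$. The edges of a node will be
read only when a constant fraction of its supply or demand is in use. Inner
nodes have neither, so we give them some. Let $a$ be a port at $B$ that is a
contact of an inner node $X$. To \emph{shift} $a$, move one unit of its supply
or demand from $B$ to $X$. Then add 1 to the capacity of $XB$ if $a$ is high,
and subtract 1 if $a$ is low. Let $N'$ be $N$ with all such ports shifted.

Grow and blossom steps occur while the flow is being computed. We represent
them in $N'$ by additions only, and call the vertices of $N'$ other than $s,t$
\emph{cells}. Initially the cells are the outer and inner nodes. A grow step
adds its two nodes as cells, with the outer port of $e'$ shifted. A blossom
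step keeps the existing cells and their terminal arcs. For each inner node of
its cycle it adds an extra cell. The ports of that node are now low; they are
the contacts of the extra cell and give it its demand. The step then ties the
cells of the new node together by infinite arcs in both directions. It uses
$O(1)$ \emph{ties} per cycle edge.

We only use $N'$ when, initially, no node has both high and low contacts.
Every cell then has at most one terminal arc, and
\begin{equation}
\label{ContactEqn}
\text{the number of contacts of a cell is at most the capacity of its terminal arc.}
\end{equation}

The algorithm \emph{scans} ports one at a time. The \emph{revealed network}
consists of the arcs of the scanned ports, the ties, and the terminal arcs of
the cells that these arcs meet. The following routine decides what to scan.
Appendix \ref{MonitorApp} proves the lemma.

\begin{lemma}
\label{MonitorLemma}
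Consider a network with integral or infinite capacities. No arc enters $s$,
leaves $t$, or joins $s$ to $t$, and terminal arcs have finite positive
capacity. A \emph{monitor} may \emph{report} terminal arcs, each at most once.
After each report an adversary adds vertices and arcs, or stops the process.
Assume the final number of arcs is $p\le b^{O(1)}$, and

\medskip
\noindent$(*)$\quad\parbox{5.7in}{if at some moment a cut of finite capacity
$\kappa$ contains no unreported terminal arc, then the maximum flow value is
at most $\kappa$ from that moment on.}
\medskip

\noindent There is a deterministic monitor that runs in time $(p+b)^{1+o(1)}$
and reports arcs of total capacity at most $8b$. Unless it is stopped, it ends
by either announcing that the maximum flow value is at least $b$, or returning
a minimum cut that contains no unreported terminal arc.
\end{lemma}

Consider a finite cut of the revealed network. Its \emph{active set} $A$
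consists of the cells on its source side and all unrevealed cells that have a
supply. Because of the ties we can regard $A$ as a set of nodes.
Fig.~\ref{AlgFig} gives the algorithm.

\begin{figure}[t]
\centering
\fbox{\begin{minipage}{0.93\textwidth}
\begin{tabbing}
\quad\=\quad\=\quad\=\quad\=\kill
{\sf procedure} \emph{halve}\\
\>make each free node outer, with load $Q$ on one port; make the other nodes neutral\\
\>{\sf for} ($\theta=R,\ldots,2R-1,R,\ldots,2R-1,\ldots$)\quad
\emph{settle}; \emph{search}\qquad{\tt /* one round */}\\
\>{\tt /*} halt as soon as an augment step leaves $\df\le k/2$, and return a matching {\tt */}\\[8pt]
{\sf procedure} \emph{settle}\\
\>{\sf while} (one of the following is possible) do the first one that is possible\\
\>\>(a) expand a nontrivial node that has $z=0$ and is not outer\\
\>\>(b) transfer a unit at a node with high and low contacts; insert and prune\\
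\>\>(c) $\mathit{step}(a)$ for an open high port $a$\\[8pt]
{\sf procedure} \emph{search}\qquad{\tt /*} initially no port is scanned {\tt */}\\
\>{\sf for} (every level port $a$) $\mathit{scan}(a)$\\
\>run the monitor on the revealed network\\
\>\>when it reports the terminal arc of a cell, \emph{scan} the unscanned contacts of that cell\\
\>{\sf if} (the monitor returns a cut)\\
\>\>do a dual adjustment on the outer nodes $O$ and inner nodes $I$ of its active set\\
\>apply an integral flow of $N$ whose value is at least the maximum of the revealed network\\
\>insert the new positive edges and prune\\[8pt]
{\sf procedure} $\mathit{scan}(a)$\\
\>mark $a$ scanned\\
\>{\sf while} (some high or scanned port $a'$ is open)\\
\>\>$\mathit{step}(a')$; {\sf if} (it was an augment step) terminate \emph{search}\\
\>reveal the arcs of $a$, if it has any
\end{tabbing}
\end{minipage}}
\caption{The halving algorithm.}
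\label{AlgFig}
\end{figure}

Here are some consequences of the code. A grow step in \emph{settle} gives the
new inner node a high contact and a low contact, so the next action is a
transfer at that node. Hence all edges of $F$ are positive whenever a node is
expanded. When \emph{search} starts, no node has both kinds of contacts and no
high port is open. Also every nontrivial inner or neutral node has $z>0$.
Loads, classes and slacks do not change in \emph{search} until the monitor
ends or an augment step occurs. Finally, whenever the monitor has control,

\medskip
\noindent$(\dagger)$\quad no high or scanned port is open.

\section{Valid dual adjustments}
\label{ValidSec}

This section shows that the revealed network satisfies $(*)$, and that the
dual adjustments are valid and make progress. The first four lemmas concern
moments when the monitor has control.

\begin{lemma}
\label{ShiftLemma}
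Shifting a port does not change the capacity of any finite cut. Hence $N$ and
$N'$ have the same finite cuts, with the same capacities.
\end{lemma}

\begin{proof}
Let $A$ be the source side of a finite cut, and let the edge of the port join
$B$ to the inner node $X$. Then $B\in A$ implies $X\in A$. Writing $[\cdot]$
for an indicator,
\[
[B\notin A]=[X\notin A]+[X\in A,\,B\notin A],\qquad
[B\in A]=[X\in A]-[X\in A,\,B\notin A].
\]
The first equation handles a high port and the second a low port.

Now consider an inner node that has been absorbed by a blossom step. Its low
contacts were on edges of the cycle. By $(\dagger)$ the edges of its high
contacts, and those of the scanned ports leading to it, also lie inside the
current node. So those shifts and arcs stay inside one node. Thus contracting
the ties of $N'$ gives $N$ with some of its ports shifted.
\end{proof}

Call a set of outer and inner nodes \emph{closed} if every eligible edge
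leaving one of its outer nodes leads to one of its inner nodes. In particular
its outer nodes have no eligible stub.

\begin{lemma}
\label{ClosedLemma}
Let a cut of the revealed network have finite capacity $\kappa$ and contain no
unreported terminal arc. Its active set $A$ is closed, and has capacity
$\kappa$ as a cut of $N$.
\end{lemma}

\begin{proof}
Every unreported cell with a supply is in $A$, and every unreported cell with
a demand is outside $A$. This holds whether or not the cell has been revealed.

We first show that no unrevealed arc of $N'$ with positive capacity leaves
$A$. Let $a$ be an unscanned port, of a cell $C$, whose edge $e$ is eligible
and leads to an inner node $X$. The port is not level, and no cell having it
as a contact has been reported. If $a$ is high it is a contact of $C$ and $X$,
so both are in $A$. If $a$ is low then $C\notin A$. In that case either
$x(e)=0$, or $a$ is a contact of $X$ and $X\notin A$. So $A$ has capacity
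$\kappa$ in $N'$, and by Lemma \ref{ShiftLemma} also in $N$.

A low port at an outer node of $A$ belongs to a reported cell. So every port
of such a node is high or scanned, and by $(\dagger)$ none is open. Thus every
eligible edge leaving the node leads to an inner node. That node is in $A$,
since the cut is finite.
\end{proof}

Later blossom steps can merge nodes of $A$ with nodes outside $A$. So $(*)$
does not follow from the network alone. It comes from a parity argument in the
graph.

\begin{lemma}
\label{StarLemma}
The revealed network satisfies $(*)$.
\end{lemma}

\begin{proof}
Take a cut as in Lemma \ref{ClosedLemma}. Let $O$ and $I$ be the outer and
inner nodes of its active set at that moment. Let $\kappa_1$ be the demand of
$O$ in $N$, and $\kappa_2$ the supply outside $O$. By (I1) and closure, the
edges from $I$ to outer nodes not in $O$ have total value
$\rho(O)-Q(|O|-|I|)$. Therefore
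\[
\kappa=\kappa_1+\kappa_2+\rho(O)-Q(|O|-|I|).
\]

Suppose that later the revealed network has a flow of integral value $v$. By
Lemma \ref{ShiftLemma} so does the network $N$ of that later moment. Applying
such a flow would give values $x'$ and loads $\rho'$ that satisfy (I1). Now
$x'/Q$ is a fractional matching of a bipartite graph. So it is the expectation
of a random matching that covers all inner nodes, and leaves each outer node
$B$ free with probability $\rho'(B)/Q$. In each free node choose a vertex with
probability proportional to its load $\rho'$. Add $M$ and extend by
Proposition \ref{DualityProp}(ii).

The result is a matching of eligible edges with at most one edge leaving each
blossom. The members of $O$ and $I$ are still blossoms. Each member of $O$ is
odd, and its eligible edges lead only to members of $I$. So at least $|O|-|I|$
vertices in $O$ are uncovered. Taking expectations gives
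$\rho'(O)\ge Q(|O|-|I|)$.

The value $v$ is the total load added to low ports. At most $\kappa_1$ is
added inside $O$. The amount added outside $O$ equals the amount removed
outside $O$ plus $\rho(O)-\rho'(O)$. The amount removed there is at most
$\kappa_2$. Hence $v\le\kappa$.
\end{proof}

\begin{lemma}
\label{ExtractLemma}
Suppose the revealed network has $p$ arcs and maximum flow value $v$. An
integral flow of $N$ of value at least $v$, using $O(p+v)$ arcs, can be found
by two maximum flow computations on networks of size $O(p+v)$.
\end{lemma}

\begin{proof}
Find an integral maximum flow $g$ of the revealed network. For each inner node
$X$ let $g_X$ be the flow on its terminal arc. Choose $g_X$ unscanned contacts
of $X$, or all of them if there are fewer. Let $N_0$ be the subnetwork of $N$
formed by the arcs of the scanned and chosen ports, together with the terminal
arcs of all nodes that are revealed or meet these arcs.

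Shift the ports whose arcs are in $N_0$ and that are contacts of inner nodes.
Each inner node $X$ gets terminal capacity at least $g_X$. Each outer node
keeps at least the supply and demand that its cells have in $N'$. So $g$, with
ties contracted, is feasible in this network. By Lemma \ref{ShiftLemma}, a
maximum flow of $N_0$ has value at least $v$.
\end{proof}

\begin{lemma}
\label{AdjustLemma}
Every round preserves the structure and the spread matching. A dual adjustment
increases $z(\Omega)$ by at least $k/4$. In a round with a dual adjustment,
every high port outside the active set loses load, and every port of an outer
node in the active set ends with positive load.
\end{lemma}

\begin{proof}
By Lemma \ref{StepLemma} we need only consider a round in which the monitor
returns a minimum cut. Let $A=O\cup I$ be its active set. By Lemmas
\ref{ClosedLemma} and \ref{ExtractLemma}, the applied flow has value equal to
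the capacity of $A$ in $N$. So it saturates the arcs leaving the source side
and uses no arc entering it. High ports outside $A$ are thus reduced to
$\theta$, and low ports in $O$ gain 2. The other ports of $O$ keep load at
least $\theta-1\ge1$. Also every edge with positive final value has both ends
in $A$ or neither.

Hence the adjustment does not change the slack of a positive edge, an edge of
$M$ or a cycle edge. Since $A$ is closed, only ineligible edges lose slack,
and they lose at most 2. Nontrivial nodes of $I$ have $z\ge1$, because they
were inner or neutral when \emph{search} started. So we have a structure and
a spread matching once the round has inserted and pruned.

Every port outside $O$ ends with load at most $\theta+1\le2R$. The total load
exceeds $Qk/2$. Summing (I1) over $A$ gives
\[
Q(|O|-|I|)=\rho(O)\ge Qk/2-4mR\ge Qk/4 .
\]
The adjustment increases $z(\Omega)$ by $|O|-|I|$.
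\end{proof}

\section{Time for halving}
\label{TimeSec}

We first count the events of the algorithm, and then implement each event in
amortized polylogarithmic time. Note that $kQ=O(mR)$.

\subsection{Counting events}

\begin{lemma}
\label{TransferLemma}
There are $O(mR^2)$ transfers, $O(mR^2)$ changes to the load of a port, and
$O(R^3)$ rounds.
\end{lemma}

\begin{proof}
Sum over all ports to define the potential
\[
P=\sum_a\big(\max\{2R-\rho(a),0\}\big)^2 .
\]
Initially $P\le8mR^2$. Carry out each applied flow one unit at a time. Every
transfer then takes a unit from a port of load at least $\theta+1$ and gives
it to a port of load at most $\theta-1$. The first term grows by at most
$2(2R-\theta)-1$, and the second falls by at least $2(2R-\theta)+1$. So $P$
falls by at least 2.

Otherwise $P$ can increase only when load is discarded, by at most $4R$ per
unit. There are at most $k$ augment steps, so by Lemma \ref{StepLemma} the
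total increase is $O(kQR)=O(mR^2)$. This bounds the transfers. The augment
steps make $O(kQ)$ further load changes.

Every round has an augment step, a dual adjustment, or at least $b$ transfers.
Lemma \ref{AdjustLemma} allows at most $60n/k$ dual adjustments, since the gap
is at most $15n$. So the number of rounds is $O(k+n/k+mR^2/b)=O(R^3)$.
\end{proof}

\begin{lemma}
\label{CountLemma}
Each of the following totals $O(mR^2)$ over the algorithm:

(i) changes of class, scans, and grow steps;

(ii) the cycle lengths of the blossoms formed or expanded, and the lengths of
the walks in case 4 of step;

(iii) changes of node labels, insertions into and deletions from $F$,
iterations of pulls, and revealed arcs.
\end{lemma}

\begin{proof}
(i) For this count regard ports of load 0 as low, whatever the label of their
node. There are $O(R^2)$ sweeps. As long as the load of a port is unchanged,
it is within 2 of $\theta$ in at most five rounds of a sweep. So the changes
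of class, and the level ports summed over all rounds, number $O(m)$ per sweep
plus $O(1)$ per load change. By \eqref{ContactEqn} and Lemma
\ref{MonitorLemma}, a round scans at most $8b$ ports that are not level. This
adds $O(bR^3)=O(mR^2)$. A grow step in \emph{settle} is followed by a
transfer. In \emph{search}, a grow step can only be made for a port at the
time it is scanned.

(ii) First consider the blossoms that are expanded as inner nodes. Those
present at the start have total cycle length $O(n)$. Let $S$ be one formed by
a blossom step, with cycle length $2j+1$. We claim $S$ lies in an outer node
of an active set at some dual adjustment, before it first stops being part of
an outer node. Otherwise $S$ and all blossoms containing it have $z=0$ when
they become neutral. Action (a) would then expand them as neutral nodes,
before any grow step.

The step that formed $S$ absorbed $j$ inner nodes, whose ports had load 0. By
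the claim and Lemma \ref{AdjustLemma}, each of these $j$ nodes has a port that
gains load before it can be inner again. Charge $S$ to these $j$ load changes.
No change is charged twice. So inner expansions have total cycle length
$O(mR^2)$.

The number of outer and inner nodes starts at $k$. It increases only in grow
steps and inner expansions, hence by $O(mR^2)$ in total. A blossom step with
cycle length $2j+1$ decreases it by $2j$. This bounds the blossom steps, and
with them the neutral expansions.

In case 4(b), let the walk be $B,X_1,B_1,\ldots,X_j,B_j,X$. Each $X_i$ has
degree 2. After $B$ is pulled we have $x(X_1B_1)=Q$, and inductively
$x(X_iB_i)=Q$. So all nodes of the walk become neutral, and the same count
bounds the walks.

(iii) The count in (ii) covers label changes. Each revealed arc comes from a
scan or a cycle edge. An edge enters $F$ in a grow step, an expansion, a
transfer of \emph{settle}, or a flow of Lemma \ref{ExtractLemma}. Each
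iteration of a pull changes a load or deletes an edge.
\end{proof}

\subsection{Data structures}

\paragraph*{The forest}
Form a forest on the vertices from the edges of $F$ and all but one cycle edge
of each blossom. Store it in top trees \cite{AHLT}. Only the edges of $F$
carry values, and they are directed from outer to inner. In time $O(\log n)$
we can link, cut, test connectivity, and find a vertex of positive load in a
given tree. In the same time we can add a directed amount along a path, find a
least decreasing edge of a path, and find the next edge of $F$ on a path. A
blossom or expand step changes this forest in $O(1)$ places per cycle edge.
Zero edges are deleted or listed as they arise, so pruning only examines
changed edges.

For \eqref{ExpandEqn} we need the total value at each child. We read the edges
of $F$ at every child except one with the most vertices, and get the last
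total by subtraction from $Q$. While an edge stays in $F$ its inner node can
only shrink. So the edge is read $O(\log n)$ times.

\paragraph*{The nodes}
As in \cite{GMG}, each node keeps its ports in a balanced tree, ordered so
that every blossom is an interval. Blossom and expand steps join and split
these trees in time $O(\log n)$ per child. Each port carries a constant number
of flags and numbers. The tree maintains their counts, sums and minima, and
allows adding a constant to all numbers of one kind.

A port records its load, its class, and whether its edge is in $F$. Both ports
of an edge are flagged if the edge is eligible and has a high port, and
likewise if it is positive and its outer port is low. The flag says which port
is responsible. When the flagged edge of a high port is found to lie inside a
node, its flags are dropped. We can now compute the terminal capacity of a
cell in time $O(\log n)$, and list its contacts in time $O(\log n)$ each.
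Changing the label of a node does not touch its ports. An open high port shows
up as a flag in a node that is not inner. (Regard stubs as leading to a dummy
neutral node with $y=0$.) We keep lists of the nodes where an action of
\emph{settle} applies. Scanned ports that become open are found from the
revealed arcs of the absorbed inner nodes. Ports are also kept in buckets by
load, to find the changes of class when $\theta$ moves.

\paragraph*{The duals}
Give a node \emph{rate} $+1$ if it is outer and has a high contact, $-1$ if it
is inner and has a high contact, and 0 otherwise. A dual adjustment changes
$z$ of every unrevealed node by its rate. So we store $z$ of a node as a
linear function of the number of adjustments, and we correct the revealed
nodes one by one. A port at vertex $v$ of node $X$ stores $y(v)-z(X)$. This
gives the slack of any edge leaving a node in time $O(\log n)$, which is all
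that a scan needs.

It remains to keep track of eligibility for high ports. We recompute the
records of a port whenever its load or class changes. Between two such times,
Lemma \ref{AdjustLemma} shows that $y$ at a high port rises in every dual
adjustment. If its edge is eligible, closure implies that the slack does not
change. Suppose its edge is ineligible and leads to a node $X$. Then the slack
equals a fixed key minus $z(X)$ minus the number of adjustments. We store the
key at the port in $X$; joins and splits update keys by adding constants. The
least key and the rate of $X$ determine when the next such edge becomes
eligible. One heap holds these times for all nodes, along with the times when
an inner node reaches $z=0$. Each key is removed, and each flag is dropped, at
most once per recomputation.

\begin{theorem}
\label{HalveTheorem}
Given a structure of gap at most $15n$ and a matching with $k$ free nodes,
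\emph{halve} returns a structure and a matching with at most $k/2$ free nodes,
in time $m^{1+o(1)}(k+n/k)^{2/3}$. It makes at most $60n/k$ dual adjustments
and does not decrease $z(\Omega)$.
\end{theorem}

\begin{proof}
Section \ref{ValidSec} proves everything except the time bound. Lemmas
\ref{TransferLemma} and \ref{CountLemma} count $O(mR^2)$ events, each taking
amortized polylogarithmic time. In a round with $p=O(m)$ revealed arcs and
flow value $v$, the monitor and the maximum flows take time
$(p+v+b)\,m^{o(1)}$. The sum of $p+v+b$ over all rounds is $O(mR^2)$.
\end{proof}

\section{Scaling}
\label{ScalingSec}

This section fits \emph{halve} into a scaling algorithm. The blocking phases
are those of Gabow and Tarjan \cite{GT}. The separation of large and small
blossoms, and the postponement of the last free vertices, are from Duan,
Pettie and Su \cite{DPS}. We give proofs for the form we need.

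\subsection{Blocking phases}

Consider a structure with a matching $M$. An edge that leaves a node is
\emph{usable} if it is unmatched with slack at most 1, or matched with slack
at least 2. Form an ordinary graph $H$ from the nodes and the usable edges, as
follows. Omit every node whose matched edge is not usable. Replace each usable
unmatched stub by an edge to a new free vertex. Delete each usable matched
stub, so that its node is free in $H$. A \emph{phase} has three parts.

\begin{enumerate}
\item Expand nontrivial nodes with $z=0$ until none remains.
\item Find a maximal set of vertex-disjoint augmenting paths of $H$, and
rematch $M$ along them. A matched stub at the end of a path is removed from
$M$.
\item Recompute $H$. Grow alternating trees in $H$ from the free nodes of the
structure, adding the blossoms found to $\Omega$. Let $O$ be the outer nodes.
Let $I$ consist of the inner nodes and the omitted nodes that are joined to
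$O$ by a usable edge. Do a dual adjustment on $O,I$.
\end{enumerate}

The maximal set of paths is found in time $O(m)$ by depth-first search
\cite{GT,G21}. So a phase takes linear time.

\begin{lemma}
\label{PhaseLemma}
A phase preserves the structure and its matching. Starting from gap $\Gamma$,
after $T$ phases the gap is at most $\Gamma+3n$, and at most $(\Gamma+3n)/T$
nodes are free.
\end{lemma}

\begin{proof}
After part 2, every node on a path is matched by an edge of slack at most 1,
so it is omitted from $H$. By maximality the new $H$ has no augmenting path.
Hence every usable edge leaving a node of $O$ leads to $I$. Any other edge
leaving such a node is unmatched with slack at least 2. So slacks stay
nonnegative. A matched edge gains slack only at an omitted node, where it goes
from at most 1 to at most 3. Part 1 ensures $z\ge1$ on the nontrivial nodes of
$I$.

Designate a vertex in each free node at the start. When a free node is
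expanded, let the child containing that vertex stay free. Let $D$ be the
designated vertices of the nodes that are free at the end. Each has had $y$
raised $T$ times. Let $M'$ be the final matching, extended as in Proposition
\ref{DualityProp}(ii). Apply part (i) of the proposition to the initial
structure $(\Omega_0,z_0)$ and part (ii) to the final one:
\[
z_0(\Omega_0)+T|D|\le c(M')+y(D)\le z(\Omega)+3n\le\opt+3n .
\]
Both claims follow.
\end{proof}

\subsection{The scaling algorithm}

The algorithm \emph{solve} returns a complete structure for given integral
costs. Adding a constant to every stub and twice that constant to every other
edge only shifts the duals of the trivial blossoms. So we assume the costs are
nonnegative $L$-bit integers. There are two versions:
\[
\text{\emph{basic:} } T=\tau=\lceil\sqrt n\,\rceil;\qquad
\text{\emph{fast:} } T=\lceil n^{2/5}\rceil,\quad \tau=T+120\,n^{3/5}.
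\]
A blossom is \emph{large} if it has more than $\tau$ vertices. Start with
working costs $\tilde c=0$, duals $z=0$, and all stubs matched. For each bit,
from the most significant, execute a \emph{scale}:

\begin{enumerate}
\item Double $\tilde c$ and add the next bit of each cost. Double $z$. Delete
the large blossoms from $\Omega$.
\item For each node $S$, take the subgraph induced by $S$ with costs
$\tilde c$, but give the stub of each vertex $v$ the cost $y(v)$. Find a
complete structure for it, and substitute that structure for the blossoms and
duals contained in $S$. The basic version uses at most $|S|$ Edmonds searches
for this. The fast version calls the basic version.
\item Set $M=\emptyset$ and execute $T$ phases.
\item (Fast version only.) While more than $n^{2/5}$ nodes are free, call
\emph{halve}.
\item In each free node choose a vertex $v$. Lower the working cost of its
stub to $y(v)$, \emph{mark} the stub, and add it to $M$.
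\end{enumerate}

After the last scale $\tilde c\le c$, with equality except on marked stubs.
Restore the costs of the marked stubs and remove them from $M$. This leaves a
structure for $c$. Complete it by Edmonds searches.

\begin{lemma}
\label{ScaleLemma}
Every scale ends with a complete structure for $\tilde c$, in which the duals
of the large blossoms total at most $n$. Step 3 ends with gap at most $15n$
and at most $15n/T$ free nodes.
\end{lemma}

\begin{proof}
We use induction on the scales. The previous perfect matching cost at most
$z(\Omega)+3n$. So after the doubling, slacks are nonnegative and the gap is
at most $7n$. Deleting the large blossoms does not decrease any slack, and it
raises the gap to at most $9n$.

The old duals contained in a node $S$ have nonnegative slacks in the instance
of step 2. So their total is at most its optimum, and the substitution loses
at most $3|S|$. The stub costs of that instance ensure that no $y(v)$
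increases. Hence the edges of $\delta(S)$ keep nonnegative slack. We obtain a
structure of gap at most $12n$ that has no large blossom. Lemma
\ref{PhaseLemma} now gives the claim about step 3.

In step 4, $k$ exceeds $n^{2/5}$ and at least halves with each call. By
Theorem \ref{HalveTheorem} the calls make at most $120\,n^{3/5}$ dual
adjustments. So in both versions steps 3 and 4 make at most $\tau$
adjustments. Each raises at most $n/\tau$ large nodes.
\end{proof}

The numbers stay small. The proof shows that a scale changes $z(\Omega)$ to at
least twice its old value minus $8n$. So $z(\Omega)\ge-8n2^L$. The stubs give
$y(v)\le2^L$. The identity $y(V)=z(\Omega)+\sum_S(|S|-1)z(S)$ then bounds
every $|y(v)|$ and $|z(S)|$ by $O(n2^L)$. In particular the instances of step
2 have costs of $O(L+\log n)$ bits.

\begin{theorem}
\label{MainTheorem}
Consider a general graph with integral edge weights of magnitude at most $W$.
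A minimum weight perfect matching (if one exists) and a maximum weight
matching can be found deterministically in time
\[
m\,n^{2/5+o(1)}\log W+O\big(m\,n^{3/10}\log^2(nW)\log n\big).
\]
For $\log W\le n^{1/10}$ this is $m\,n^{2/5+o(1)}\log W$.
\end{theorem}

\begin{proof}
For a perfect matching, give each stub the cost $nW+1$. For a maximum weight
matching, negate the weights and give each stub the cost 0. Multiply all costs
by $3n+1$. A matching of cost at most $\opt+3n$ is then optimum, so it
suffices to call \emph{solve}. Take $L=\Theta(\log(nW))$.

A scale of the basic version takes time $O(m\sqrt n\log n)$ and marks
$O(\sqrt n)$ stubs. With its final searches, the basic version takes time
$O(m\sqrt n\,L\log n)$.

Now consider a scale of the fast version. The instances of step 2 are
disjoint, and each has $O(n^{3/5})$ vertices. Together they take time
$O(m\,n^{3/10}L\log n)$. Step 3 takes time $O(m\,n^{2/5})$. Step 4 makes
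$O(\log n)$ calls, each with $n^{2/5}<k\le15\,n^{3/5}$. So $k+n/k=O(n^{3/5})$,
and by Theorem \ref{HalveTheorem} the calls take time $m\,n^{2/5+o(1)}$. There
are $L$ scales. They mark at most $n^{2/5}L$ stubs, so the final searches take
time $O(m\,n^{2/5}L\log n)$.
\end{proof}

\paragraph*{$f$-factors}
An $f$-factor is a subgraph in which each vertex $v$ has degree exactly
$f(v)$. We use Tutte's reduction to matching, made sparse by a rearrangeable
network as in \cite{O}. Here $m$ counts edges with multiplicity.

\begin{corollary}
\label{FactorCor}
For $\log W\le m^{1/10}$, a maximum weight $f$-factor of a multigraph can be
found deterministically in time $m^{7/5+o(1)}\log W$.
\end{corollary}

\begin{proof}
Let a vertex $v$ have degree $d\ge f(v)$. Deleting inputs and outputs from a
Bene\v s network \cite{Be} gives an acyclic digraph of size $O(d\log 2d)$ with
$d$ inputs and $d-f(v)$ outputs. Any $d-f(v)$ of its inputs can be joined to
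the outputs by vertex-disjoint paths. Replace each internal vertex $w$ by an
edge $w^-w^+$, each input by a vertex $w^+$, each output by a vertex $w^-$,
and each arc $uw$ by an edge $u^+w^-$. These edges have weight 0. Attach the
$d$ edge ends at $v$ to distinct inputs.

Counting the two sides of this gadget shows that a perfect matching uses
exactly $f(v)$ of the attached edge ends. The disjoint paths show that any
$f(v)$ of them can be used. So perfect matchings correspond to $f$-factors of
the same weight. The new graph has $O(m\log m)$ vertices and edges. Negate the
weights and apply Theorem \ref{MainTheorem}.
\end{proof}

\appendix
\section{The monitor}
\label{MonitorApp}

We prove Lemma \ref{MonitorLemma}. The method is the incremental interior
point method of \cite{CKL,BLS,CKLMP}, with optimistic capacities and locks as
in \cite{O}.

We use the \emph{min-ratio cycle solver} of \cite[Section 3]{CKLMP}; see also
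\cite[Section 5]{KMPS}. This is a deterministic data structure for a digraph
with at most $\Lambda$ arcs. Each arc has a length $\ell_e>0$ and a gradient
$g_e$, both quasipolynomially bounded. Write
$\|\Delta\|=\sum_e\ell_e|\Delta_e|$. The solver has a quality
$\gamma=\Lambda^{-o(1)}$, and it is given an accuracy $\varepsilon$ and a step
size $\sigma\le\varepsilon\gamma$. It maintains a circulation $f$ implicitly,
and one linear function of $f$ explicitly. Arcs can be inserted with flow 0. A
\emph{cycle step} has one of two outcomes:
\begin{itemize}
\item It \emph{fails}, certifying that no circulation $\Delta\ne0$ has
$g\cdot\Delta\le-\|\Delta\|/2$.
\item It adds to $f$ a circulation $\Delta$ with $g\cdot\Delta=-\sigma$ and
$\|\Delta\|\le\sigma/\gamma$. It \emph{returns} some arcs with their flows,
and their lengths and gradients may then be changed. Between two returns of an
arc, $\ell_ef_e$ changes by at most $\varepsilon$.
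\end{itemize}
Initializing the solver or reading all of $f$ takes time $\Lambda^{1+o(1)}$.
Every other operation takes amortized time $\Lambda^{o(1)}$, including its
returned arcs.

\paragraph*{The potential}
Fix $K=b^{O(1)}$ with $K\ge100\max\{p,b\}$. Let $\eta=1/K$ and
$\alpha=1/(100\ln K)$. Let $\Lambda$ be the least power of 2 that is at least
$b$ and exceeds the current number of arcs. Give an arc of capacity $u$ the
\emph{working bounds}
\[
[l_e,h_e]=\begin{cases}
[0,2b]&\text{unreported terminal arc}\\
[u/4,u]&\text{reported terminal arc}\\
[0,\min\{u,2b\}]&\text{any other arc.}
\end{cases}
\]
Its two \emph{margins} are $f_e-l_e+\eta$ and $h_e-f_e+\eta$. Add an
unconstrained arc $r$ from $t$ to $s$. The monitor keeps a circulation $f$
with positive margins, initially 0. It also keeps a target $Z$, initially $b$.
Let $D=Z-f_r$, and sum over all margins $d$ to define
\[
\Psi=\Lambda\ln(5D)+\sum_d d^{-\alpha}.
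\]
Let $g$ be the gradient of $\Psi$. Let $\ell_r=\Lambda/(4D)$. For any other
arc let $\ell_e$ be the sum of $\alpha d^{-1-\alpha}$ over its two margins.

\paragraph*{The algorithm}
Take $\varepsilon$ to be a small constant times $\alpha\gamma$, and
$\sigma=\varepsilon\gamma$. Repeat cycle steps, updating $g$ and $\ell$ on the
returned arcs, and obey these rules.

\begin{enumerate}
\item If an unreported terminal arc is returned with $f_e\ge u/2$, report it
and change its working bounds. Insert the arcs added by the adversary.
\item If $f_r\ge b-1/2$, announce that the maximum flow value is at least $b$.
\item If a cycle step fails and $D>1$, set $Z=\lfloor f_r+D/2\rfloor+1/4$.
\item If a cycle step fails and $D\le1$, return a minimum cut for the
capacities $h$.
\end{enumerate}
Reinitialize the solver whenever $Z$ or $\Lambda$ changes. We show by
induction that margins stay positive and $D\ge1/5$.

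\paragraph*{Progress}
Every margin is at most $K$, so $\ell_e\ge\alpha/(2d)$ for both margins $d$ of
$e$. Thus between updates of an arc, its margins change by a factor of
$1\pm O(\varepsilon/\alpha)$. The same holds for $D$. So margins stay
positive, and the stored $g_e$ and $\ell_e$ are always within
$O(\varepsilon/\alpha)\,\ell_e$ of their true values. A successful cycle step
therefore changes $\Psi$ by at most
$-\sigma+O(\varepsilon/\alpha)\,\sigma/\gamma\le-\sigma/2$.

An unreported terminal arc always has $f_e\le3u/4$. So just after a report
both of its margins are at least $1/4$. A report or an insertion increases
$\Psi$ by at most 4, since $\eta^{-\alpha}\le2$. Rule 3 multiplies $D$ by at
most $3/4$, so it decreases $\Psi$ by $\Omega(\Lambda)$. Also $5D\le K$, which
bounds the effect of increasing $\Lambda$. The initial value of $\Psi$ plus
all its increases is thus at most $\Lambda(\ln K+8)$. In particular
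\begin{equation}
\label{PsiEqn}
0\le\sum_d d^{-\alpha}\le\Psi\le\Lambda(\ln K+8).
\end{equation}
So the margins are quasipolynomially bounded. There are $(p+b)^{1+o(1)}$ cycle
steps, and $O(\log K)$ reinitializations for each value of $\Lambda$. This
gives the time bound.

\paragraph*{Correctness}
The circulation violates the true bounds of each arc by less than $\eta$, and
$p\eta\le1/100$. Hence
\begin{equation}
\label{LowerEqn}
\text{every cut has true capacity at least } f_r-1/100 .
\end{equation}
By integrality the announcement of rule 2 is correct. The lower bounds on the
arcs leaving $s$ total at most $f_r+1/100<b$, and so do those on the arcs
entering $t$. So the reported arcs have total capacity at most $8b$.

Suppose a cycle step fails. Let $\kappa$ be the minimum cut capacity for $h$.
We claim
\begin{equation}
\label{UpperEqn}
\kappa<f_r+D/2 .
\end{equation}
Augment $f$ along $st$-paths as far as possible within the bounds
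$[l_e-\eta,h_e+\eta]$, adjusting $f_r$. Call the result $f^*$. It saturates
some cut. No terminal arc enters the source side of that cut, so the entering
arcs have $l_e=0$. Thus $f^*_r\ge\kappa$. Let $\Delta=f^*-f$. Under $\Delta$ a
margin $d$ decreases by at most $d$. It contributes 0 to
$g\cdot\Delta+\|\Delta\|$ if it increases, and at most $2\alpha d^{-\alpha}$
if it decreases. The arc $r$ contributes $-3\Lambda\Delta_r/(4D)$. If
\eqref{UpperEqn} were false then $\Delta_r\ge D/2$, and \eqref{PsiEqn} would
give
\[
g\cdot\Delta+\|\Delta\|\le2\alpha\Lambda(\ln K+8)-3\Lambda/8<0 .
\]
For the stored values this implies $g\cdot\Delta\le-\|\Delta\|/2$,
contradicting the failure.

By \eqref{UpperEqn} we have $\kappa<b$. So a minimum cut for $h$ contains no
unreported terminal arc, and its true capacity is $\kappa$. In rule 3 the new
target is at least $\kappa+1/4$. By $(*)$ and \eqref{LowerEqn}, $f_r$ is at
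most $\kappa+1/100$ from then on. So $D\ge1/5$ is preserved. Before the first
use of rule 3 it is preserved by rule 2. In rule 4, \eqref{LowerEqn} and
\eqref{UpperEqn} show that every cut has true capacity greater than
$\kappa-1$. So the returned cut is a minimum cut. This proves Lemma
\ref{MonitorLemma}. \hfill$\Box$

\begin{thebibliography}{99}
\footnotesize

\bibitem{AHLT}
S. Alstrup, J. Holm, K. de Lichtenberg and M. Thorup,
``Maintaining information in fully dynamic trees with top trees'',
{\em ACM Trans.\ Algorithms} 1, 2, 2005, pp.\ 243--264.

\bibitem{Be}
V.E. Bene\v s,
{\em Mathematical Theory of Connecting Networks and Telephone Traffic},
Academic Press, 1965.

\bibitem{BHR}
A. Bernstein, J. Holm and E. Rotenberg,
``Online bipartite matching with amortized $O(\log^2n)$ replacements'',
{\em J.\ ACM} 66, 5, 2019.

\bibitem{B}
J. van den Brand, L. Chen, R. Kyng, Y.P. Liu, R. Peng, M. Probst Gutenberg,
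S. Sachdeva and A. Sidford,
``A deterministic almost-linear time algorithm for minimum-cost flow'',
{\em FOCS} 2023; arXiv:2309.16629.

\bibitem{BLS}
J. van den Brand, Y.P. Liu and A. Sidford,
``Dynamic maxflow via dynamic interior point methods'',
{\em STOC} 2023; arXiv:2212.06315.

\bibitem{CKLMP}
L. Chen, R. Kyng, Y.P. Liu, S. Meierhans and M. Probst Gutenberg,
``Almost-linear time algorithms for incremental graphs: cycle detection, SCCs,
$s$-$t$ shortest path, and minimum-cost flow'',
{\em STOC} 2024; arXiv:2311.18295.

\bibitem{CKL}
L. Chen, R. Kyng, Y.P. Liu, R. Peng, M. Probst Gutenberg and S. Sachdeva,
``Maximum flow and minimum-cost flow in almost-linear time'',
{\em FOCS} 2022; arXiv:2203.00671.

\bibitem{CGS}
M. Cygan, H.N. Gabow and P. Sankowski,
``Algorithmic applications of Baur-Strassen's theorem: shortest cycles,
diameter, and matchings'', {\em J.\ ACM} 62, 4, 2015.

\bibitem{DHZ}
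R. Duan, H. He and T. Zhang,
``A scaling algorithm for weighted $f$-factors in general graphs'',
{\em ICALP} 2020.

\bibitem{DPS}
R. Duan, S. Pettie and H.-H. Su,
``Scaling algorithms for weighted matching in general graphs'',
{\em ACM Trans.\ Algorithms} 14, 1, 2018, Article 8.

\bibitem{E}
J. Edmonds,
``Maximum matching and a polyhedron with 0,1-vertices'',
{\em J.\ Res.\ Nat.\ Bur.\ Standards} 69B, 1965, pp.\ 125--130.

\bibitem{G85}
H.N. Gabow,
``A scaling algorithm for weighted matching on general graphs'',
{\em FOCS} 1985, pp.\ 90--100.

\bibitem{G18}
H.N. Gabow,
``Data structures for weighted matching and extensions to $b$-matching and
$f$-factors'', {\em ACM Trans.\ Algorithms} 14, 3, 2018, Article 39.

\bibitem{G20}
H.N. Gabow,
``A weight-scaling algorithm for $f$-factors of multigraphs'',
arXiv:2010.01102, 2020.

\bibitem{G21}
H.N. Gabow,
``Blocking trails for $f$-factors of multigraphs'', arXiv preprint, December 2021.

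\bibitem{GT}
H.N. Gabow and R.E. Tarjan,
``Faster scaling algorithms for general graph matching problems'',
{\em J.\ ACM} 38, 4, 1991, pp.\ 815--853.

\bibitem{GMG}
Z. Galil, S. Micali and H.N. Gabow,
``An $O(EV\log V)$ algorithm for finding a maximal weighted matching in
general graphs'', {\em SIAM J.\ Comput.} 15, 1, 1986, pp.\ 120--130.

\bibitem{KMPS}
R. Kyng, S. Meierhans, M. Probst Gutenberg and A. Sulser,
``A simpler and faster min-cost flow solver via min-ratio cycles from distance
oracles'', arXiv:2609.23852, 2026.

\bibitem{LLZ}
G.Z. Li, J. Li and J. Zhang,
``Maximum cardinality matching in $n^{2+o(1)}$ time'', arXiv:2610.40591, 2026.

\bibitem{O}
OpenAI,
``Almost-linear-time maximum-cardinality matching in general graphs'',
preprint, September 2026, {\tt github.com/openai/math}.

\end{thebibliography}

\end{document}
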